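\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\tv}[1]{\big\| #1 \big\|_{\mathrm{TV}}}

\begin{document}

\begin{center}
{\bf\LARGE Sparse simulation of arbitrarily long\\[4pt] random walks on directed graphs}

\vspace{.2in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the task of sampling the position of a random walk after exactly $L$ steps on a
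weighted directed graph with $n$ vertices and $m$ edges. Without assuming reversibility,
aperiodicity or mixing, we show that the $L$-step kernel is, up to error $\eps$ in total
variation from every starting vertex, the expected $L$-step kernel of a random chain with
$\Ot(n/\eps)$ transitions. This chain can be built from an edge stream in $\Ot(n/\eps)$ space,
with polylogarithmically many passes in general and one pass for Eulerian graphs. The best
earlier near-linear-space algorithm makes about $\sqrt{L}$ passes. For the endpoint of the walk,
this answers a question of Panigrahy and of Chen et al. The same construction samples the
endpoint, and approximates $L$-step expectations in the sup-norm, in time
$m^{1+o(1)}\poly(\log L,1/\eps)$.
\end{abstract}

\section{Introduction}

Let $V$ be the vertex set of a weighted directed graph with $n$ vertices and $m$ edges, and let
$P$ be the transition matrix of its random walk. Given a starting vertex $s$ and a length $L$,
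possibly far larger than $n$, we wish to draw a sample
\begin{align}\label{eq:goal}
X_L \sim P^L(s,\cdot).
\end{align}
Closely related tasks are to estimate the entries of $P^L$, and to evaluate $P^L y$ for a bounded
function $y$.

These tasks arise in link analysis, in the transient analysis of stochastic models, and in the
simulation of randomized algorithms. When the graph is available only as a stream of edges, direct
simulation spends one pass per step. Das Sarma, Gollapudi and Panigrahy~\cite{DGP11} reduced the
number of passes to about $\sqrt L$ with near-linear memory. Panigrahy~\cite{Pan09} asked whether
polylogarithmically many passes suffice, and also how to approximate the resulting distribution and
its most likely vertices. Chen et al.~\cite{CKP21} asked the first question again. Since their lower
bounds apply only to algorithms that output the whole trajectory, they also asked what is possible
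when only the last vertex is required.

Two special cases are governed by linear systems. If the length is geometrically distributed, the
law of the endpoint is a personalized PageRank vector. If the chain is reversible, its spectrum is
real, and rational approximation reduces high powers to a few linear systems~\cite{OSV12}. For a
directed graph and a prescribed length, no such reduction is available. The spectrum can fill out
the unit circle, and $P^L(s,\cdot)$ can change completely from one step to the next.

One might hope to replace the graph by a spectral sparsifier. There are directed sparsifiers that
preserve all powers of $P$ as operators on $\ell_2(\pi)$, where $\pi$ is the stationary
law~\cite{AKM20,APP23}. For a walk started at one vertex, however, passing from this norm to total
variation loses a factor $\pi(s)^{-1/2}$. Some loss is unavoidable, since no single sparse graph
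reproduces even one step of the walk on the complete graph.

Our approach is to ask for accuracy \emph{on average over the sparsifier}, which is all that
sampling requires. The difficulty is that the walk reuses the same random edges arbitrarily often,
so that an unbiased estimate of $P$ gives a biased estimate of $P^L$. We bound this bias uniformly
in $L$. Our contributions are as follows.
\begin{itemize}[leftmargin=*,itemsep=0pt]
\item Every Eulerian graph has a random reweighted subgraph with $\Ot(n/\eps)$ edges whose
transition matrix $\Pt$ satisfies $\tv{\E\Pt^L-P^L}\le\eps$ for \emph{every} $L$
(Theorem~\ref{thm:mix}).
\item For any directed graph, problem~\eqref{eq:goal} can be solved to error $\eps$ with
$\Ot(n/\eps)$ bits and polylogarithmically many passes (Theorem~\ref{thm:stream}).
\item With random access to the graph, it can be solved in almost-linear time, with
polylogarithmic dependence on $L$ (Theorem~\ref{thm:time}).
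\item We derive corresponding bounds for estimating $P^L$ and $P^Ly$, and show that in a stream
such estimates cannot have polylogarithmic dependence on $1/\eps$.
\end{itemize}

\subsection{Related work}

\paragraph{Random walks in streams:}
Jin~\cite{Jin19} showed that sampling a trajectory of length $L\le n$ in one pass requires
$\widetilde\Theta(nL)$ space on directed graphs. Chen et al.~\cite{CKP21} obtained the bound
$\widetilde\Theta(n\sqrt L)$ for two passes. They also proved that $\widetilde\Omega(n\sqrt L)$
space is needed, with any number of passes, if the starting vertex is revealed only at the end. Our
algorithms work in that setting, so this barrier does not apply to endpoints. Other results concern
random-order streams~\cite{KKP22} and graphs of large minimum degree~\cite{EKSZ26}.

\paragraph{Directed Laplacians and sparsification:}
The papers~\cite{CKP16,CKP17,CKK18} compute stationary distributions and PageRank vectors in nearly
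linear time. From them we take the reduction to Eulerian graphs by gradually lowering a restart
probability, and the use of a sparsifier as a preconditioner. Our sparsifier is the short-cycle
sampling scheme of Chu et al.~\cite{CGP18}, applied to the bipartite lift as by Ahmadinejad et
al.~\cite{APP23}. The spectral and sparsity bounds in Theorem~\ref{thm:mix}(a) are essentially due
to those authors; parts (b) and (c) are new.

\paragraph{Powers of a transition matrix:}
Repeated squaring with sparsification was used by Peng and Spielman~\cite{PS14}. The closest
results to ours are the directed versions in~\cite{AKM20,APP23}. In particular, \cite{APP23}
sparsifies $P^L$ in nearly linear time, with a guarantee in $\ell_2(\pi)$. For total variation from
a given vertex of a general chain, the best running time known to us was
$\Ot(\min\{m+L,\,n^{\omega}\})$, by direct simulation or by matrix multiplication with exponent
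$\omega$.

\paragraph{Notation:}
For stochastic matrices $S,S'$, we write
$\tv{S-S'}=\max_s\max_{0\le y\le 1}|(Sy-S'y)(s)|$ for the largest total variation distance between
corresponding rows. Inequalities between quadratic forms are meant to hold at every argument.
Throughout, $\eps\in(0,1/2]$.

\section{Problem set-up and the cycle-halving algorithm}

We first describe the computational models and the matrices on which the algorithm operates, and
then the algorithm itself.

\subsection{Problem formulation}

The input graph has positive integer weights with sum at most a known bound $w_{\rm tot}$, and
every vertex has an outgoing edge. It is \emph{Eulerian} if the incoming and outgoing weights agree
at each vertex. We set $\Lambda=\log(2nLw_{\rm tot}/\eps)$, and $\Ot$ hides powers of $\Lambda$. A
streaming algorithm reads the edges in an arbitrary order, once per pass, and its memory is counted
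in bits. Running times refer to a word RAM with $O(\Lambda)$-bit words.

It is convenient to keep the tails and heads of edges apart. A \emph{flow matrix} is a matrix $A$
of nonnegative integers, with no zero row or column, whose rows and columns are indexed by disjoint
sets $U$ and $W$. Its row sums $\mu$ and column sums $\nu$ are its \emph{margins}. We put
$N=|U|+|W|$, fix an upper bound $M$ on the sum of the entries, and set
\[
\ell=\lceil\log_2(8M/\eps)\rceil\ge4 .
\]
For any real matrix $B\ge0$ with margins $(\mu,\nu)$, let $P_B(u,w)=B(u,w)/\mu(u)$. A \emph{return
kernel} is a stochastic matrix $R$ from $W$ to $U$ with $\nu R=\mu$, so that $P_BR$ is a Markov
chain on $U$. An Eulerian graph corresponds to the case in which $U$ and $W$ are copies of $V$ and
$R$ is the identity.

For functions $F,G$ on $U\cup W$ and a matrix $E$ indexed by $U\times W$, define
\[
\En_B(F)=\sum_{u,w}B(u,w)\big(F(u)-F(w)\big)^2,\qquad
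F^\top EG=\sum_{u,w}F(u)E(u,w)G(w),
\]
and let $\|E\|_A=\sup\{|F^\top EG|:\En_A(F)\le1,\ \En_A(G)\le1\}$. The effective resistance is
$\Res(u,w)=\sup\{(F(u)-F(w))^2:\En_A(F)\le1\}$. If $B$ has the same margins as $A$, then
$\En_B(F)-\En_A(F)=-2F^\top(B-A)F$. Hence
\begin{align}\label{eq:compare}
\|B-A\|_A\le\tfrac18\quad\Longrightarrow\quad \tfrac34\En_A\le\En_B\le\tfrac54\En_A .
\end{align}

\subsection{The cycle-halving algorithm}

Algorithm~\ref{alg} stores $A$ as lists of \emph{arcs}, which are edges of a bipartite multigraph
on $U\cup W$. Two parallel arcs count as a cycle of length two. The arcs of any cycle split into
two alternating halves. Doubling one half and deleting the other leaves the margins unchanged.

\begin{algorithm}[h]
\caption{Cycle halving}\label{alg}
\begin{algorithmic}[1]
\STATE For each $2^i$ in the binary expansion of $A(u,w)$, put an arc $(u,w)$ in the list
$\mathcal A_i$.
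\FOR{$i=0,\dots,\ell-1$}
\STATE Choose a family $\mathcal C_i$ of arc-disjoint cycles in $\mathcal A_i$, and remove them
from $\mathcal A_i$.
\STATE For each $C\in\mathcal C_i$, pick one alternating half by a fair coin and add it to
$\mathcal A_{i+1}$.
\ENDFOR
\RETURN the matrix $\At$ to which each arc left in $\mathcal A_i$ contributes $2^i$.
\end{algorithmic}
\end{algorithm}

Given a cycle length $g\ge2$, set $\rho=c_0\eps/(g^5\ell^4)$, where $c_0>0$ is a small universal
constant. We impose three requirements on the choice of cycles.
\begin{enumerate}[label=(R\arabic*),itemsep=0pt]
\item Each $C\in\mathcal C_i$ has at most $g$ arcs, all of which satisfy $2^i\Res(u,w)\le\rho$.
\item The family $\mathcal C_i$ does not depend on the coins of levels $i$ and higher.
\item At most $h$ of the arcs left in $\mathcal A_i$ satisfy $2^i\Res(u,w)\le\rho/4$.
\end{enumerate}
To meet them, it suffices to know estimates $r$ with $\Res\le r\le4\Res$. Call an arc of
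$\mathcal A_i$ \emph{light} if $2^ir\le\rho$. A multigraph with $N$ vertices and at least $2N$
edges has a subgraph of minimum degree three, and hence a cycle of length at most $2\log_2N+2$.
Removing short cycles of light arcs greedily therefore gives $g=2\log_2N+2$ and $h=2N$.

\section{Main results}

We begin with the guarantee for Algorithm~\ref{alg}, and then turn to its implementation in each of
the two models.

\subsection{Long walks as mixtures of sparse walks}

\begin{theorem}\label{thm:mix}
Under requirements (R1)--(R3), the output $\At$ has the same margins as $A$, and there is an event
$\mathcal G$ of probability at least $1-4^{-\ell}$ for which the following hold.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item On $\mathcal G$, we have $\|\At-A\|_A\le1/8$, and at most $5N/\rho+\ell h$ arcs remain.
\item For every return kernel $R$ and every $L\ge0$,
\begin{align}\label{eq:bias}
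\tv{\E\big[(P_{\At}R)^L\big]-(P_AR)^L}\le\eps .
\end{align}
\item For every such $R$ and $L$, every $s\in U$ and $y\in[0,1]^U$, and every $\lambda>0$,
\[
\Prob\Big[\mathcal G\cap\Big\{\big|\big((P_{\At}R)^Ly-(P_AR)^Ly\big)(s)\big|\ge\eps+\lambda\Big\}\Big]
\le2e^{-\lambda^2/\eps}.
\]
\end{enumerate}
\end{theorem}
\noindent The proof is in Section~\ref{sec:pf-mix}.

\medskip
With the greedy choice of cycles, $\At$ has $O(N\ell^4\log^5N/\eps)$ nonzero entries. This number
does not involve $L$, and the algorithm uses neither $L$ nor the starting vertex. The expectation
in~\eqref{eq:bias} cannot be removed, as the complete graph shows.

\subsection{Sampling from a stream}

For graphs that are not Eulerian, our chains have one auxiliary state $\partial$. We regard
$P^t(s,\cdot)$ as giving it mass zero, and compare only the rows indexed by $s\in V$.

\begin{theorem}\label{thm:stream}
For any directed graph, a streaming algorithm with $O(\Lambda^3)$ passes and $\Ot(n/\eps)$ bits of
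memory constructs a stochastic matrix $\Pt$ such that
\[
\tv{\E\Pt^t-P^t}\le\eps\qquad\text{for all }t\le L.
\]
For an Eulerian graph, one pass suffices, the memory does not depend on $L$, and the bound holds
for all $t$.
\end{theorem}
\noindent The proof is in Section~\ref{sec:pf-stream}.

\medskip
To solve problem~\eqref{eq:goal}, one runs the stored chain for $L$ steps from $s$, with no further
access to the stream. The memory is $\Ot(n)$ for any $\eps\ge1/\mathrm{polylog}(n)$. The guarantee
concerns one sample at a time: samples drawn from the same $\Pt$ may be correlated.

\subsection{Sampling in almost-linear time}

Running a sparse chain for $L$ steps is still slow. Because~\eqref{eq:bias} is uniform in the
starting vertex and in the length, it can be combined with repeated squaring.

\begin{theorem}\label{thm:time}
Let $J=\lfloor\log_2L\rfloor$. For any directed graph, in time
$\Ot\big((m+n/\eps^2)\,n^{o(1)}\big)$ one can construct random sparse stochastic matrices
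$P_0,\dots,P_J$ such that, for every $t\le L$ with binary expansion $t=\sum_ib_i2^i$,
\[
\tv{\E\big[P_0^{b_0}P_1^{b_1}\cdots P_J^{b_J}\big]-P^t}\le\eps .
\]
\end{theorem}
\noindent The proof is in Section~\ref{sec:pf-time}. After this preprocessing, a sample for any
starting vertex and any length $t\le L$ takes at most $J+1$ transitions.

\subsection{Limits of improvement}

The next result shows that the number of passes in Theorem~\ref{thm:stream} must grow, and that
transition probabilities cannot be computed to high precision with similar resources.

\begin{proposition}\label{prop:lower}
(a) An algorithm that solves~\eqref{eq:goal} to error $1/20$ on all unweighted directed graphs with
$\Ot(n)$ bits needs $\Omega(\log n/\log\log n)$ passes for some $L\le\exp(O(\log^2n))$.

(b) A $p$-pass algorithm with $S$ bits that distinguishes $P^L(s,v)=0$ from $P^L(s,v)\ge n^{-3}$
with probability $2/3$ has $pS=\Omega(n^2)$, even when $L\le n$ and the weights are at most $n^2$.
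\end{proposition}
\noindent Both parts follow by short reductions, given in Appendix~\ref{app:lower}.

\section{Consequences for specific estimation problems}

We now pass from sampling to estimation.

\subsection{Transition probabilities and likely vertices}

\begin{corollary}
With $O(\Lambda^3)$ passes and $\Ot(n/\eps^2)$ bits, one can construct $\Pt$ such that, with
probability at least $1-\eps$, we have $|\Pt^t(s,v)-P^t(s,v)|\le\eps$ for all $s,v\in V$ and all
$t\le L$.
\end{corollary}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:stream} with accuracy $\eps'=c\eps^2/\Lambda$, for a small
constant $c$. Outside an event of probability at most $\eps'$, it applies Algorithm~\ref{alg} to an
Eulerian graph whose first $L$ powers are within $\eps'$ of those of $P$. Apply
Theorem~\ref{thm:mix}(c) with $\lambda=\eps/2$ and $y$ the indicator of $v$, and take a union bound
over $(s,v,t)$.
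\end{proof}

In particular, for any $k$, one can list the $k$ most likely endpoints up to an additive error of
$2\eps$ in their probabilities.

\subsection{Expectations from all starting vertices}

\begin{corollary}
Given $y\in[0,1]^V$, one can compute in time $\Ot\big((m/\eps^2+n/\eps^4)\,n^{o(1)}\big)$ a vector
$\hat y$ such that $\|\hat y-P^Ly\|_\infty\le\eps$ with probability at least $1-\eps$.
\end{corollary}

\begin{proof}
Set $y(\partial)=0$, and average $P_0^{b_0}\cdots P_J^{b_J}y$ over $O(\Lambda/\eps^2)$ independent
runs of Theorem~\ref{thm:time} with accuracy $\eps/2$. Hoeffding's inequality and a union bound
over the coordinates give the claim.
\end{proof}

For comparison, iterating the map $y\mapsto Py$ takes time $\Theta(mL)$.

\section{Proofs}

This section proves the three theorems. The two lemmas that carry the analysis of
Theorem~\ref{thm:mix} are stated where they are needed, and proved in Section~\ref{sec:key}.

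\subsection{Proof of Theorem~\ref{thm:mix}}\label{sec:pf-mix}

The argument has four steps:
\begin{itemize}[leftmargin=*,itemsep=0pt]
\item we interpolate continuously between $A$ and $\At$;
\item we state an energy inequality weighted by the law of the walk;
\item we use it to bound two derivatives of the $L$-step kernel, uniformly in $L$;
\item we conclude by It\^o's formula.
\end{itemize}

For $C\in\mathcal C_i$, let $E_C$ be the matrix to which the arcs of $C$ contribute $+2^i$ and
$-2^i$ alternately. Its row and column sums vanish. Define
\[
\En_C(F)=2^i\sum_{(u,w)\in C}\big(F(u)-F(w)\big)^2,\qquad [F]_C=\En_C(F)^{1/2},
\]
and let $\osc_C(F)$ be the difference between the largest and smallest values of $F$ on $C$. Since
constants may be subtracted from $F$ and $G$, and by the Cauchy--Schwarz inequality along the
cycle,
\begin{align}\label{eq:cycle}
|F^\top E_CG|\le g2^i\,\osc_C(F)\,\osc_C(G),\qquad 2^i\osc_C(F)^2\le g\,[F]_C^2 .
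\end{align}

Let $A_i$ be the matrix represented by the lists just before level $i$ is processed. Then $A_0=A$,
$A_\ell=\At$ and $A_{i+1}=A_i+\sum_{C\in\mathcal C_i}\xi_CE_C$. By (R2), the $\xi_C$ are
independent fair signs given $A_i$ and $\mathcal C_i$. Arc-disjointness and (R1) give
\begin{align}\label{eq:family}
\sum_{C\in\mathcal C_i}\En_C\le\En_{A_i},\qquad \En_C\le g\rho\,\En_A .
\end{align}

\subsubsection*{Step 1: Continuous interpolation}

As in Brownian rounding for discrepancy problems~\cite{LM15}, we realize $\xi_C$ as the final value
of a standard Brownian motion $\xi_C(\tau)$ stopped on reaching $\pm1$, independently for each
cycle. Put
\[
B_i(\tau)=A_i+\sum_{C\in\mathcal C_i}\xi_C(\tau)E_C .
\]
This matrix is nonnegative and has margins $(\mu,\nu)$. Call level $i$ \emph{good} if
$\sup_\tau\|B_i(\tau)-A_i\|_A<1/(8\ell)$ and all its motions have stopped by time $10\ell$. Let
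$\mathcal G$ be the event that every level is good.

Condition on $\mathcal C_i$ and on the earlier levels, and suppose that those levels are good. Then
$\En_{A_i}\le\frac54\En_A$ by~\eqref{eq:compare}. Consider the space of functions with squared norm
$\En_A$, modulo functions of norm zero. It is a Hilbert space of dimension at most $N$. Let $X_C$
be the operator on it that represents the form $F^\top E_CG$. By~\eqref{eq:cycle}
and~\eqref{eq:family}, both $\|X_CG\|^2$ and $\|X_C^*G\|^2$ are at most $g^5\rho\,\En_C(G)$. Hence
$\sum_CX_C^*X_C$ and $\sum_CX_CX_C^*$ have norm at most $v=\frac54g^5\rho$. The inequality for
matrix Rademacher series~\cite[Theorem~1.5]{Tro12} then states that
\[
\Prob\big[\|A_{i+1}-A_i\|_A\ge a\big]\le2Ne^{-a^2/(2v)}\qquad\text{for all }a\ge0 .
\]
Set $a_0=1/(16\ell)$. Doob's inequality for the bounded submartingale
$(\|B_i(\tau)-A_i\|_A-a_0)_+$ gives
\[
\Prob\Big[\sup_\tau\|B_i(\tau)-A_i\|_A\ge2a_0\Big]
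\le\frac1{a_0}\int_{a_0}^\infty2Ne^{-a^2/(2v)}\,da
\le\frac{2Nv}{a_0^2}e^{-a_0^2/(2v)}\le2^{-4\ell}.
\]
The last step holds for small $c_0$, because $N\le2^\ell$ and $a_0^2/(2v)\ge\ell^2/(640c_0)$.

From any point of $[-1,1]$, the mean time to reach $\pm1$ is at most one. A given motion therefore
survives to time $10\ell$ with probability at most $2^{-5\ell}$, and there are at most $M\le2^\ell$
motions. Summing over levels gives $\Prob[\mathcal G^c]\le2\ell\,2^{-4\ell}\le4^{-\ell}$.

On $\mathcal G$ we have $\|\At-A\|_A\le1/8$. The sum of $2^i\Res$ over all remaining arcs is the
trace of $\En_{\At}$ relative to $\En_A$, which is at most $\frac54N$. Thus at most $5N/\rho$ of
these arcs have $2^i\Res>\rho/4$. Together with (R3), this proves part (a).

\subsubsection*{Step 2: A weighted energy inequality}

Fix a real matrix $B\ge0$ with margins $(\mu,\nu)$, a return kernel $R$, a vertex $s\in U$ and a
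length $L$. Define functions $x_t$ by $x_1(u)=\mathbf 1\{u=s\}/\mu(s)+1/M$ and
\begin{align}\label{eq:forward}
x_t(w)=\frac1{\nu(w)}\sum_uB(u,w)x_t(u),\qquad
x_{t+1}(u)=\frac1{\mu(u)}\sum_w\nu(w)R(w,u)x_t(w),
\end{align}
where $u\in U$ and $w\in W$. Then $\mu(u)(x_t(u)-1/M)=(P_BR)^{t-1}(s,u)$. Both operations
in~\eqref{eq:forward} are averages, so $1/M\le x_t\le2$. Moreover $\sum_u\mu(u)x_t(u)\le2$. Our
weight is
\[
\omega_t=x_t^{(1-\gamma)/2},\qquad\text{where }\gamma=1/\ell .
\]
We say that functions $z_1,\dots,z_L$ on $U\cup W$, together with $z_{L+1}$ on $U$, \emph{solve the
backward equation with sources} $b_t\in\mathbb R^U$ if
\begin{align}\label{eq:backward}
z_t(w)=\sum_uR(w,u)z_{t+1}(u),\qquad
\mu(u)z_t(u)=\sum_wB(u,w)z_t(w)+b_t(u).
\end{align}

\begin{lemma}\label{lem:energy}
Every solution of~\eqref{eq:backward} satisfies
\[
\sum_{t=1}^L\En_B(\omega_tz_t)\le8\ell\,\|z_{L+1}\|_\infty^2
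+4\ell\sum_{t=1}^L\sum_{u\in U}\omega_t(u)^2z_t(u)b_t(u).
\]
\end{lemma}

Testing an equation against a power of a positive solution is a classical device in parabolic
regularity theory~\cite{Mos64}. Here the exponent $1-\gamma$ is close enough to one that
$\omega_t^2$ is comparable to $x_t$. Its strict concavity is what controls the energy of the
product $\omega_tz_t$.

\subsubsection*{Step 3: Bounds on the derivatives}

Fix also $y\in[0,1]^U$, and let $f(B)=\big((P_BR)^Ly\big)(s)$. With $\mu$ held fixed, this is a
polynomial in the entries of $B$. Write $\partial_C$ for the derivative in the direction $E_C$.

\begin{lemma}\label{lem:deriv}
Suppose that $\sum_{C\in\mathcal C_i}\En_C\le2\En_B$, and that $\En_C\le\theta\En_B$ for each
$C\in\mathcal C_i$. Then
\[
\max\Big\{\sum_{C\in\mathcal C_i}\big(\partial_Cf(B)\big)^2,\ \sum_{C\in\mathcal C_i}\big|\partial_C^2f(B)\big|\Big\}
\le2^{18}g^4\ell^2\theta .
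\]
\end{lemma}

\subsubsection*{Step 4: Completing the proof}

Run the processes $B_0,\dots,B_{\ell-1}$ one after another, each for time $10\ell$. Stop as soon as
a level is seen not to be good, and let $\widehat B$ be the final matrix. On $\mathcal G$ we have
$\widehat B=\At$.

Until it is stopped, the process satisfies $\|B-A\|_A\le1/8$. By~\eqref{eq:compare}
and~\eqref{eq:family}, Lemma~\ref{lem:deriv} applies throughout with $\theta=2g\rho$. The Brownian
motions are independent, so It\^o's formula contains no mixed derivatives. It expresses
$f(\widehat B)-f(A)$ as a continuous martingale plus a drift. The quadratic variation of the
martingale and the absolute value of the drift are each at most
\[
10\ell^2\cdot2^{19}g^5\ell^2\rho=10\cdot2^{19}c_0\,\eps\le\eps/2 .
\]
Since $f(\At)$ and $f(\widehat B)$ lie in $[0,1]$, we obtain
$|\E f(\At)-f(A)|\le\eps/2+4^{-\ell}\le\eps$. As $s$ and $y$ were arbitrary, part (b) follows. A
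continuous martingale with quadratic variation at most $\eps/2$ deviates by $\lambda$ with
probability at most $2e^{-\lambda^2/\eps}$, which gives part (c). \qed

\subsection{Proofs of the key lemmas for Theorem~\ref{thm:mix}}\label{sec:key}

\subsubsection{Proof of Lemma~\ref{lem:energy}}

Let $\Phi_t=\sum_u\mu(u)\omega_t(u)^2z_t(u)^2$ and $\Psi_t=\sum_w\nu(w)\omega_t(w)^2z_t(w)^2$.
Jensen's inequality, applied first to the square and then to the concave map
$x\mapsto x^{1-\gamma}$, gives
\begin{align}\label{eq:return}
\Psi_t\le\sum_{w,u}\nu(w)R(w,u)\,\omega_t(w)^2z_{t+1}(u)^2\le\Phi_{t+1}.
\end{align}
Now fix $t$ and omit it from the notation. Put
\[
T_1=\sum_{u,w}B(u,w)\,\omega(u)^2\big(z(w)-z(u)\big)^2,\qquad
T_2=\sum_{u,w}B(u,w)\big(\omega(w)^2-\omega(u)^2\big)z(w)^2 .
\]
By~\eqref{eq:backward}, we have $\sum_wB(u,w)(z(w)-z(u))=-b(u)$. Expanding the square in $T_1$
therefore yields
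\begin{align}\label{eq:identity}
T_1+T_2=\Psi-\Phi+2\sum_u\omega(u)^2z(u)b(u).
\end{align}

To bound $T_2$ from below, we use the inequality
\begin{align}\label{eq:scalar}
1-r^{1-\gamma}+(1-\gamma)(r-1)\ge\gamma\big(1-r^{(1-\gamma)/2}\big)^2\qquad(r>0).
\end{align}
With $q=r^{(1-\gamma)/2}$, it reads $(1-\gamma)q^{2/(1-\gamma)}+2\gamma q\ge(1+\gamma)q^2$, which
is the weighted inequality of arithmetic and geometric means. Take $r=x(u)/x(w)$
in~\eqref{eq:scalar}, multiply by $B(u,w)\omega(w)^2z(w)^2$, and sum. The terms containing $r-1$
cancel by~\eqref{eq:forward}, leaving
\[
T_2\ge\gamma\sum_{u,w}B(u,w)\big(\omega(w)-\omega(u)\big)^2z(w)^2 .
\]
Since $(\omega z)(w)-(\omega z)(u)=\omega(u)(z(w)-z(u))+(\omega(w)-\omega(u))z(w)$, it follows that
\[
\En_B(\omega z)\le2T_1+2T_2/\gamma\le2\ell\,(T_1+T_2).
\]
Sum this bound over $t$ and use~\eqref{eq:identity}. By~\eqref{eq:return}, we have
$\sum_t(\Psi_t-\Phi_t)\le\Phi_{L+1}$. Finally, $\omega^2\le M^{1/\ell}x\le2x$, so that
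$\Phi_{L+1}\le4\|z_{L+1}\|_\infty^2$. \qed

\subsubsection{Proof of Lemma~\ref{lem:deriv}}

We first bound the derivative of the value function in the sup-norm. We then feed this bound into
Lemma~\ref{lem:energy} to obtain an estimate that can be summed over the cycles.

\paragraph{Two inequalities on a cycle:}
Fix $C$ and a time $t$, and omit both subscripts. Let $\bar\omega$ be the maximum of $\omega$ on
$C$. For any function $z$, we have
\begin{align*}
\osc(x)&\le4\bar\omega\,\osc(\omega),\\
\bar\omega\,\osc(z)&\le\osc(\omega z)+2\|z\|_\infty\osc(\omega),\\
\osc(\omega^2z)&\le\bar\omega\big\{\osc(\omega z)+\|z\|_\infty\osc(\omega)\big\}.
\end{align*}
The first line holds because $dx/d\omega=\frac2{1-\gamma}\omega x^\gamma\le4\omega$. The second
follows from $\bar\omega z=\omega z+(\bar\omega-\omega)z$, and the third from
$\omega^2z=\omega\cdot\omega z$. Combining these bounds with~\eqref{eq:cycle} gives, for any
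functions $z$ and $z'$,
\begin{align}
|x^\top E_Cz|&\le4g^2[\omega]\big\{[\omega z]+2\|z\|_\infty[\omega]\big\},\label{eq:c1}\\
|(\omega^2z)^\top E_Cz'|&\le g^2\big\{[\omega z]+\|z\|_\infty[\omega]\big\}
\big\{[\omega z']+2\|z'\|_\infty[\omega]\big\}.\label{eq:c2}
\end{align}

\paragraph{Formulas for the derivatives:}
Let $(y_t)$ solve~\eqref{eq:backward} with $y_{L+1}=y$ and no sources. Then $0\le y_t\le1$ and
$f(B)=y_1(s)$. Differentiating~\eqref{eq:backward} shows that $z_t=\partial_Cy_t$ solves it with
sources $E_Cy_t$, and that $\partial_C^2y_t$ solves it with sources $2E_Cz_t$. Both have terminal
value zero. At time $1$ and vertex $s$, a solution with terminal value zero equals
$\sum_t\sum_u(x_t(u)-1/M)\,b_t(u)$. The columns of $E_C$ sum to zero, so the constant $1/M$ drops
out, and
\begin{align}\label{eq:duhamel}
\partial_Cf=\sum_{t=1}^Lx_t^\top E_Cy_t,\qquad
\partial_C^2f=2\sum_{t=1}^Lx_t^\top E_Cz_t .
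\end{align}

\paragraph{The first derivative:}
Define $\sigma_C^2=\sum_{t=1}^L\big([\omega_t]_C^2+[\omega_ty_t]_C^2\big)$. Apply
Lemma~\ref{lem:energy} to the constant solution $1$ and to $(y_t)$. With the assumptions on
$\En_C$, this gives
\begin{align}\label{eq:sigma}
\sigma_C^2\le16\ell\theta,\qquad\sum_C\sigma_C^2\le32\ell .
\end{align}
By~\eqref{eq:c1}, \eqref{eq:duhamel} and the Cauchy--Schwarz inequality,
\begin{align}\label{eq:first}
|\partial_Cf|\le12g^2\sigma_C^2\le\zeta,\qquad\text{where }\zeta=192g^2\ell\theta .
\end{align}
Hence $\sum_C(\partial_Cf)^2\le384g^2\ell\zeta$. The number $\zeta$ depends on neither the starting
vertex nor the length. Applying~\eqref{eq:first} with start $u$ and length $L+1-t$ therefore shows
that $|z_t(u)|\le\zeta$. The values of $z_t$ on $W$ are averages of such values, so
$\|z_t\|_\infty\le\zeta$ for all $t$.

\paragraph{The second derivative:}
Let $\chi^2=\sum_t[\omega_tz_t]_C^2$. We use in turn the bound $\En_C\le\theta\En_B$,
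Lemma~\ref{lem:energy} for $(z_t)$, and~\eqref{eq:c2} with the Cauchy--Schwarz inequality:
\[
\chi^2\le4\ell\theta\sum_t\big|(\omega_t^2z_t)^\top E_Cy_t\big|
\le12g^2\ell\theta\,(\chi+\zeta\sigma_C)\,\sigma_C
\le\zeta\sigma_C\,(\chi+\zeta\sigma_C).
\]
This quadratic inequality implies that $\chi\le2\zeta\sigma_C$. Returning to~\eqref{eq:c1}
and~\eqref{eq:duhamel}, we find that
\[
|\partial_C^2f|\le8g^2\big(\sigma_C\chi+2\zeta\sigma_C^2\big)\le32g^2\zeta\,\sigma_C^2 .
\]
By~\eqref{eq:sigma}, the sum over $C$ is at most $1024g^2\ell\zeta\le2^{18}g^4\ell^2\theta$. \qed

\subsection{Proof of Theorem~\ref{thm:stream}}\label{sec:pf-stream}

We use the following standard fact, obtained by merging and reducing spectral
sparsifiers~\cite{SS11,McG14}. While reading an undirected graph with $N$ vertices and integer
weights of sum at most $M$, one can maintain a factor-two approximation to the Laplacian quadratic
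form of the part read so far. This takes $N\,\mathrm{polylog}(NM/\delta)$ bits and fails with
probability at most $\delta$. In what follows, we make all failure probabilities at most
$2^{-c\Lambda}$, for a large constant $c$, by reducing $\delta$ and enlarging $M$.

\subsubsection*{Step 1: One pass for a flow matrix}

The fact above, run with its own randomness, provides the estimates $r$ for the current prefix of
the stream. When an entry of $A$ arrives, insert its arcs into the lists and visit the levels in
increasing order. While $\mathcal A_i$ has at least $2N$ light arcs, select a short cycle of light
arcs by a fixed rule, and halve it as in Algorithm~\ref{alg}.

The coins of level $i$ affect only higher lists, so (R2) holds. Resistances can only decrease as
entries arrive, so a cycle that satisfies (R1) when chosen satisfies it for every longer prefix.
Requirement (R3) holds after each update. Thus, after each update, the lists are an output of
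Algorithm~\ref{alg} for the current prefix, with its zero rows and columns deleted.

By Theorem~\ref{thm:mix}(a) and a union bound over at most $M$ prefixes, the lists always hold
$N\poly(\ell)/\eps$ arcs, except with probability $M4^{-\ell}$. If they grow larger, we abort and
return the identity chain. Theorem~\ref{thm:mix}(b), with accuracy $\eps/2$ and $R=I$, now proves
the Eulerian case.

\subsubsection*{Step 2: Eulerian completion}

Let $\kappa\in\{1,\frac12,\frac14,\dots\}$ and $K=(1-\kappa)P$. Call a row vector $\pi$
\emph{$\kappa$-balanced} if
\[
\|\mathbf 1-\pi(I-K)\|_1\le\tfrac12 .
\]
Such a vector satisfies $\pi-\pi K\ge\frac12$ entrywise. Hence $\pi\ge\frac12$, and also
$\|\pi\|_1\le2n/\kappa$. With $Z=32n/\kappa$, define for $u,w\in V$
\begin{align*}
d(u)&=\lceil Z\pi(u)\rceil,& A(u,w)&=\lfloor Z\pi(u)K(u,w)\rfloor,\\
A(u,\partial)&=d(u)-\textstyle\sum_{w\in V}A(u,w),& A(\partial,w)&=d(w)-\textstyle\sum_{u\in V}A(u,w).
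\end{align*}
The last two quantities are positive integers. The result is an Eulerian graph on
$V\cup\{\partial\}$ of total weight $O(n^2/\kappa^2)$, which we call the \emph{completion}. Once
$\pi$ and the out-weights of the input are stored, one pass over the input generates one pass over
$A$, with the edges at $\partial$ placed last.

Let $K'$ be the restriction of $P_A$ to $V$. Then $K'\le K$ entrywise, and
\begin{align}\label{eq:round}
\sum_w\big(K(u,w)-K'(u,w)\big)\le\frac{n+1}{d(u)}\le\frac\kappa8 .
\end{align}
By coupling the two walks, $\tv{P_A^t-P^t}\le2\kappa t$. It therefore suffices to find a balanced
vector for the largest $\kappa\le\eps/(8L)$, and to apply Step 1 to its completion with accuracy
$\eps/4$.

\subsubsection*{Step 3: Computing a balanced vector}

We follow the scheme of~\cite{CKP16,CKP17}. The vector $\mathbf 1$ is $1$-balanced. We show how to
pass from $\kappa$ to $\kappa/2$ in $O(\Lambda^2)$ passes, which gives $O(\Lambda^3)$ passes in
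all.

Let $A$ be the completion for $\kappa$, and compute $\At$ by Step 1 with accuracy $1/2$. Let
$D=\mathrm{diag}(d)$, and let $H$ and $\widetilde H$ be the restrictions of $D-A$ and $D-\At$ to
$V$. Regard a row vector $\phi\in\mathbb R^V$ as a function on both copies of $V\cup\{\partial\}$,
equal to zero at $\partial$. Then $\En_A(\phi)=2\phi H\phi^\top$ and
$\En_{\At}(\phi)=2\phi\widetilde H\phi^\top$. Moreover
$\|\phi\|_2^2\le\En_A(\phi)\le4M\|\phi\|_2^2$, because $A(u,\partial)\ge1$.

To solve a system $\phi H=b$, we iterate
\[
\phi_{k+1}=\phi_k+(b-\phi_kH)\widetilde H^{-1},\qquad \phi_0=0,
\]
using one pass per step. The errors $e_k=\phi_k-bH^{-1}$ satisfy
$e_{k+1}\widetilde H=e_k(\widetilde H-H)$. Theorem~\ref{thm:mix}(a) and~\eqref{eq:compare} give
\[
\tfrac38\En_A(e_{k+1})\le e_{k+1}\widetilde He_{k+1}^\top
\le\tfrac18\,\En_A(e_k)^{1/2}\En_A(e_{k+1})^{1/2}.
\]
So the error contracts by a factor of three in each step. After $O(\Lambda)$ passes, the vector
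$v=\phi_kD$ satisfies $\|b-v(I-K')\|_1\le\frac18\|b\|_1$. The row sums of $K'$ are at most
$1-\kappa$, so this implies $\|v\|_1\le\frac9{8\kappa}\|b\|_1$.

Now put $K^+=(1-\kappa/2)P$ and start from $\pi^+=0$. Compute the residual
$b=\mathbf 1-\pi^+(I-K^+)$ in one pass, find $v$ as above, and add $v$ to $\pi^+$. The new residual
is $b-v(I-K')+v(K^+-K')$. By~\eqref{eq:round}, its $\ell_1$-norm is at most
\[
\big(\tfrac18+\tfrac98\cdot\tfrac58\big)\|b\|_1=\tfrac{53}{64}\|b\|_1 .
\]
After $O(\log n)$ repetitions, $\pi^+$ is $(\kappa/2)$-balanced.

Both iterations contract in norms that are within a factor $2^{O(\Lambda)}$ of the Euclidean norm.
It is therefore enough to keep $O(\Lambda)$ bits of each coordinate. Systems in the stored matrix
$\widetilde H$ can be solved to this precision in $\Ot(n)$ bits, for instance by gradient descent on
the normal equations. \qed

\subsection{Proof of Theorem~\ref{thm:time}}\label{sec:pf-time}

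We use three known randomized algorithms. Their failure probabilities can be reduced to
$2^{-c\Lambda}$ by repetition.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item A PageRank vector with restart probability $\kappa$ can be computed to accuracy $\delta$ in
time $m\,\mathrm{polylog}(nw_{\rm tot}/(\kappa\delta))$~\cite{CKP16,CKK18}.
\item The effective resistances of all edges of an undirected graph can be estimated within a
factor of two in nearly linear time~\cite{SS11}.
\item A graph with $N$ vertices and $m'$ edges can be split, in time $m'N^{o(1)}$, into
edge-disjoint cycles of length $N^{o(1)}$ and at most $N^{1+o(1)}$ other edges~\cite{CGP18}. (For a
multigraph, we first pair off parallel edges.)
\end{enumerate}

Put $k=\lceil\log_2(n+1)\rceil$ and $\eps'=\eps/\big(6+6J(k+1)\big)$. By (ii) and (iii),
Algorithm~\ref{alg} with accuracy $\eps'$ can be run with $g=N^{o(1)}$ and $h=N^{1+o(1)}$. On a
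matrix with $m'$ nonzero entries, it takes time $\Ot(m'N^{o(1)})$ and returns
$\Ot(N^{1+o(1)}/\eps)$ entries on the event $\mathcal G$. If the output is larger, we replace it by
a matrix with the same margins and at most $N$ entries, built greedily. We call this operation
\emph{sparsifying}. For any return kernel, it changes each expected power by at most $2\eps'$.

By (i), we can compute a $\kappa$-balanced vector with $\kappa\le\eps/(8L)$ and form its
completion. We multiply the completion by an integer so that all its degrees $d(u)$ are at least
$(n+1)^2L/\eps'$. Sparsifying the result gives a matrix $A^{(0)}$. Write
$\bar V=V\cup\{\partial\}$.

\paragraph{Squaring a sparse chain:}
Let $A=A^{(i)}$, and label $\bar V$ by distinct strings of $k$ bits. For $0\le j\le k$, a vertex
$v$ and a string $\alpha$ of length $j$, let $\nu_j(v,\alpha)$ be the total weight of the edges
from $v$ to labels that begin with $\alpha$. Let $W_j$ be the set of pairs with
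$\nu_j(v,\alpha)>0$, so that $W_0$ is a copy of $\bar V$. Let $S_j$ be the kernel from $W_{j-1}$ to
$W_j$ that appends one bit to $\alpha$, with probability proportional to $\nu_j$. Finally, let
$S_{k+1}$ send $(v,\alpha)\in W_k$ to the vertex labelled $\alpha$ in $W_{k+1}=\bar V$, and put
$\nu_{k+1}=d$. Then
\[
P_A=S_1\cdots S_{k+1},\qquad \nu_{j-1}S_j=\nu_j .
\]
Each $S_j$ has at most two nonzero entries per row. Also, $|W_j|$ is at most the number of nonzero
entries of $A$, which is both $\Ot(n^{1+o(1)}/\eps)$ and at most $(n+1)^2$.

Starting from $B_0=A$, we form $B_j$ for $j=1,\dots,k+1$ as follows. The matrix $B_{j-1}S_j$ has
integer margins $(d,\nu_j)$. Round its entries down, and restore the margins greedily with at most
$|\bar V|+|W_j|$ further integer entries. This moves at most $(n+1)^2$ units of weight in each row,
so it changes the transition kernel by at most $\eps'/L$ in total variation. Sparsify the result to
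obtain $B_j$. We set $A^{(i+1)}=B_{k+1}$.

The product $R_j=S_{j+1}\cdots S_{k+1}$ is a return kernel for $B_j$. The chains $Q_j=P_{B_j}R_j$
therefore satisfy
\[
\tv{\E[Q_j^t\mid A,B_{j-1}]-Q_{j-1}^t}\le3\eps'\qquad\text{for all }t\le L .
\]
Writing $P_i=P_{A^{(i)}}$, we have $Q_0=P_i^2$ and $Q_{k+1}=P_{i+1}$. Hence
\begin{align}\label{eq:square}
\tv{\E\big[P_{i+1}^t\mid P_0,\dots,P_i\big]-P_i^{2t}}\le3(k+1)\eps'\qquad\text{for all }t\le L .
\end{align}
Every $B_j$ has $\Ot(n^{1+o(1)}/\eps^2)$ nonzero entries, which gives the stated running time.

\paragraph{Summing the errors:}
Fix $t\le L$, and define $Y_i=P_0^{b_0}\cdots P_{i-1}^{b_{i-1}}P_i^{\lfloor t/2^i\rfloor}$. Then
$Y_0=P_0^t$, and $Y_J$ is the product in the theorem. With $t'=\lfloor t/2^{i+1}\rfloor$, we have
\[
Y_{i+1}-Y_i=P_0^{b_0}\cdots P_i^{b_i}\big(P_{i+1}^{t'}-P_i^{2t'}\big).
\]
Multiplication on the left by a stochastic matrix does not increase $\tv{\cdot}$.
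So~\eqref{eq:square} gives $\tv{\E Y_J-\E Y_0}\le3J(k+1)\eps'$. The first sparsification adds
$2\eps'$, for a total of at most $\eps/2$. The completion adds $2\kappa L\le\eps/4$, and the
possible failure of (i) adds less than $\eps/4$. \qed

\section{Discussion}

We have shown that the position of a random walk at a prescribed time can be sampled from a random
sparse chain. This gives near-linear space and almost-linear time on all directed graphs, with only
polylogarithmic dependence on the length. The analysis rests on Lemma~\ref{lem:energy}, which
converts the usual $\ell_2$ conditions for sparsification into bounds that hold from every starting
vertex. Three questions remain unresolved here.
\begin{itemize}[leftmargin=*]
\item \textbf{High-accuracy sampling:} Our memory bound is linear in $1/\eps$.
Proposition~\ref{prop:lower}(b) excludes polylogarithmic dependence for estimation, but not for
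drawing a single endpoint.
\item \textbf{The whole distribution:} We sample from $P^L(s,\cdot)$ and estimate its entries, but
we do not output a vector close to it in $\ell_1$. We do not know whether this is possible with
$\Ot(n)$ bits and polylogarithmically many passes.
\item \textbf{Nearly linear time:} The factor $n^{o(1)}$ in Theorem~\ref{thm:time} comes only from
the short cycle decomposition. A version of Lemma~\ref{lem:deriv} for other degree-preserving
perturbations might remove it.
\end{itemize}

\begin{thebibliography}{EKSZ26}
\small
\bibitem[AKM+20]{AKM20} A.~Ahmadinejad, J.~Kelner, J.~Murtagh, J.~Peebles, A.~Sidford and
S.~Vadhan. High-precision estimation of random walks in small space. \emph{FOCS}, 2020.
\bibitem[APP+23]{APP23} A.~Ahmadinejad, J.~Peebles, E.~Pyne, A.~Sidford and S.~Vadhan. Singular
value approximation and sparsifying random walks on directed graphs. \emph{FOCS}, 2023.
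\bibitem[CGP+18]{CGP18} T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani and J.~Wang. Graph
sparsification, spectral sketches, and faster resistance computation, via short cycle
decompositions. \emph{FOCS}, 2018.
\bibitem[CKK+18]{CKK18} M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao and
A.~Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU
factorizations. \emph{FOCS}, 2018.
\bibitem[CKP+16]{CKP16} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford and A.~Vladu.
Faster algorithms for computing the stationary distribution, simulating random walks, and more.
\emph{FOCS}, 2016.
\bibitem[CKP+17]{CKP17} M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford and
A.~Vladu. Almost-linear-time algorithms for Markov chains and new spectral primitives for directed
graphs. \emph{STOC}, 2017.
\bibitem[CKP+21]{CKP21} L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song and H.~Yu.
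Near-optimal two-pass streaming algorithm for sampling random walks over directed graphs.
\emph{ICALP}, 2021.
\bibitem[DGP11]{DGP11} A.~Das Sarma, S.~Gollapudi and R.~Panigrahy. Estimating PageRank on graph
streams. \emph{J. ACM} 58, 2011.
\bibitem[EKSZ26]{EKSZ26} K.~Efremenko, G.~Kol, R.~R. Saxena and Z.~Zhang. Universally optimal
streaming algorithm for random walks in dense graphs. \emph{ITCS}, 2026.
\bibitem[GO16]{GO16} V.~Guruswami and K.~Onak. Superlinear lower bounds for multipass graph
processing. \emph{Algorithmica} 76, 2016.
\bibitem[Jin19]{Jin19} C.~Jin. Simulating random walks on graphs in the streaming model.
\emph{ITCS}, 2019.
\bibitem[KKP22]{KKP22} J.~Kallaugher, M.~Kapralov and E.~Price. Simulating random walks in random
streams. \emph{SODA}, 2022.
\bibitem[KS92]{KS92} B.~Kalyanasundaram and G.~Schnitger. The probabilistic communication
complexity of set intersection. \emph{SIAM J. Discrete Math.} 5, 1992.
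\bibitem[LM15]{LM15} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the
edges. \emph{SIAM J. Comput.} 44, 2015.
\bibitem[McG14]{McG14} A.~McGregor. Graph stream algorithms: a survey. \emph{SIGMOD Record} 43,
2014.
\bibitem[Mos64]{Mos64} J.~Moser. A Harnack inequality for parabolic differential equations.
\emph{Comm. Pure Appl. Math.} 17, 1964.
\bibitem[OSV12]{OSV12} L.~Orecchia, S.~Sachdeva and N.~K. Vishnoi. Approximating the exponential,
the Lanczos method and an $\Ot(m)$-time spectral algorithm for balanced separator. \emph{STOC},
2012.
\bibitem[Pan09]{Pan09} R.~Panigrahy. Random walks. Problem 22 in \emph{Open Problems in Sublinear
Algorithms} (sublinear.info), 2009.
\bibitem[PS14]{PS14} R.~Peng and D.~A. Spielman. An efficient parallel solver for SDD linear
systems. \emph{STOC}, 2014.
\bibitem[SS11]{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective
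resistances. \emph{SIAM J. Comput.} 40, 2011.
\bibitem[Tro12]{Tro12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.} 12, 2012.
\end{thebibliography}

\appendix
\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

\paragraph{Part (a):}
Consider the problem of deciding in $p$ passes, with probability $9/10$, whether two vertices $s,v$
of an undirected $k$-vertex graph are at distance at most $2p+2$. For $p$ up to a small multiple of
$\log k/\log\log k$, Guruswami and Onak~\cite{GO16} show that this requires
$k^{1+1/(2p+2)}/(p\log k)^{O(1)}$ bits.

Form $2p+3$ layers, each a copy of the vertex set. Direct edges from each vertex to its own copy
and to its neighbors in the next layer. In the last layer, give $v$ a loop, and send every other
vertex to the copy of $s$ in the first layer. Start the walk at that copy of $s$.

If the distance exceeds $2p+2$, the walk never reaches the loop. Otherwise, each trip through the
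layers reaches it with probability at least $k^{-(2p+2)}$. For some $L=k^{O(p)}$, the walk then
ends there with probability at least $19/20$. A sampler thus decides the distance problem using
$k(p\log k)^{O(1)}$ bits. Since $n=(2p+3)k$, this forces $p=\Omega(\log n/\log\log n)$.

\paragraph{Part (b):}
Deciding whether two sets $X,Y\subseteq\{1,\dots,k\}^2$, held by different players, intersect
requires $\Omega(k^2)$ bits of communication~\cite{KS92}. Take vertices $a_i,v_i,b_i$ for
$1\le i\le k$, and an absorbing vertex $o$, so that $n=3k+1$. Include the path
$a_1\to\dots\to a_k\to o$ with weights $k^2$. With unit weights, include the path
$b_1\to\dots\to b_k\to o$ and the edges $v_j\to o$. The first player adds a unit edge $a_i\to v_j$
for each $(i,j)\in X$, and the second adds a unit edge $v_j\to b_i$ for each $(i,j)\in Y$.

A walk from $a_1$ to $b_k$ that passes through $a_i\to v_j\to b_{i'}$ has length $k+1+i-i'$. Hence
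$P^{k+1}(a_1,b_k)=0$ if $X\cap Y=\emptyset$, and otherwise
\[
P^{k+1}(a_1,b_k)\ge\Big(1+\frac1k\Big)^{-k}\cdot\frac1{k^2+k}\cdot\frac1{k+1}\ge n^{-3}.
\]
The players can simulate $p$ passes by exchanging $2pS$ bits, so $pS=\Omega(n^2)$. \qed

\end{document}
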